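\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\pa}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\title{ON THE TWO-DIMENSIONAL HYPERBOLIC NAVIER--STOKES EQUATIONS:\\ BLOW-UP OF THE KINETIC ENERGY FOR EVERY POSITIVE RELAXATION TIME}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the hyperbolic relaxation of the two-dimensional incompressible Navier--Stokes equations due to Brenier, Natalini, and Puel. Its solutions are known to be global when the relaxation time is small in terms of the data. We show that this restriction cannot be removed. For every positive viscosity and relaxation time, in the plane, on the torus, and in every smooth bounded domain, there are unforced solutions of any prescribed finite smoothness that blow up in finite time. The singularity forms on a circle, and both the kinetic energy and the maximal speed grow like $(T-t)^{-1}$. The proof combines a self-similar solution of a third order in time wave equation, geometric optics, and a correction of the Cauchy data that cancels the nonlocal effect of the pressure. Weighted energy estimates and a fixed-point argument then give an exact solution.
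\end{abstract}

\section{Introduction}
Relaxation models replace an instantaneous constitutive law by one with a short response time. They are used in heat conduction, in acoustics, and in the approximation of viscous flows. For an incompressible fluid with velocity $u$, pressure $\pi$, and momentum flux $\mathbf V$, the balance laws read
\[
u_t+\dv \mathbf V+\nabla\pi=0,\qquad \dv u=0 .
\]
The law $\mathbf V=u\otimes u-\nu\nabla u$, with viscosity $\nu>0$, gives the Navier--Stokes equations. Its Maxwell--Cattaneo counterpart is
\[
\tau\mathbf V_t+\mathbf V=u\otimes u-\nu\nabla u,
\]
with relaxation time $\tau>0$. Eliminating $\mathbf V$ and setting $p=\pi+\tau\pi_t$ yields the hyperbolic Navier--Stokes equations
\begin{equation}\label{HNS}
\tau u_{tt}+u_t-\nu\Delta u+\dv(u\otimes u)+\nabla p=0,\qquad \dv u=0 .
\end{equation}
This paper concerns \eqref{HNS} in two space dimensions, where the limiting problem $\tau=0$ is globally well-posed for data of any size.

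Brenier, Natalini, and Puel \cite{BNP} proved global existence on the torus for data in $H^2\times H^1$, provided $\tau$ lies below a threshold depending on the data, and they justified the limit $\tau\to0$. For small $\tau$, data in $H^1(\R^2)\times L^2(\R^2)$ are treated in Ref.~\cite{PR}; see also Ref.~\cite{Hachicha}. Bounded domains with no-slip boundary conditions are considered in Ref.~\cite{IRZ}, again for small $\tau$ and data that are not too large. Without such a restriction the energy method gives no bound, not even for $\|u(t)\|_{L^2}$. To our knowledge, it has remained open whether large solutions are global.

Blow-up is known for the hyperbolic Burgers equation \cite{Escudero}, for other model problems \cite{Schoewe}, and for relaxed compressible flows \cite{Baerlin,Zhao}. Incompressibility creates two obstacles. The nonlinearity in \eqref{HNS} is a gradient on plane and on circular flows, so there is no one-dimensional reduction. Moreover, the pressure destroys finite speed of propagation, so a singular solution cannot be localized by a cut-off.

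Kaltenbacher and Nikoli\'c \cite{KN} treat the acoustic analogue of \eqref{HNS}, the Jordan--Moore--Gibson--Thompson equation. Since parabolic regularity is unavailable, they use an auxiliary state (see also Ref.~\cite{KLM}) to regard that third order equation as a weakly damped wave equation. They then control the quadratic gradient nonlinearity by higher order energy estimates with parameter-independent constants, and close the argument by a fixed point. We also use energy estimates and a fixed point, but backward from a singularity, where the constants must be independent of the order of a singular weight.

A third order equation also governs the singularity itself. A shear flow $W$ amplifies a beam of short waves crossing it obliquely, and the Reynolds stress $R$ of the beam drives the shear flow. If $t$ is the time remaining until blow-up, $x$ is the coordinate across the shear layer, and $(c,\beta)$ is the direction of the beam, then to leading order
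\begin{equation}\label{model}
W_{tt}-W_{xx}=R_x,\qquad R_t-cR_x+\beta WR=0 .
\end{equation}
Thus $(\pa_t^2-\pa_x^2)(\pa_t-c\pa_x)\log R+\beta R_x=0$, and $W$ is the auxiliary state that reduces this to a wave equation.

We borrow several ideas. Solving backward from an approximate singular solution goes back to Refs.~\cite{Merle,BW}. The cancellation of the self-interaction of a transverse wave is classical \cite{CC}, as are the expansions of geometric optics \cite{Rauch}. Producing a prescribed stress by fast oscillations is the basic step of convex integration \cite{DLS}. Oscillations also sustain the self-similar mean flow in OpenAI's construction for the forced three-dimensional Navier--Stokes equations; see Ref.~\cite{LR}. Finally, our removal of the obstructions to solving an elliptic equation with prescribed support is in the spirit of Ref.~\cite{Corvino}.

\section{Main results}
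Throughout, $\Omega$ is the plane, a flat two-dimensional torus, or a bounded planar domain with smooth boundary. In the last case we impose $u=0$ on $\pa\Omega$. Points of $\Omega$ are denoted by $X$.

\begin{theorem}\label{main}
Let $\tau,\nu>0$, and let $m\ge2$ be an integer. There exist $T>0$, a circle $\Gamma\subset\Omega$, and a solution
\[
u\in\bigcap_{j=0}^m C^j\big([0,T);H^{m-j}(\Omega)\big)
\]
of \eqref{HNS} such that, for some $C>0$ and all $t$ close to $T$,
\[
\frac{C^{-1}}{T-t}\le\|u(t)\|_{L^2}^2\le\frac{C}{T-t},\qquad
\frac{C^{-1}}{T-t}\le\|u(t)\|_{L^\infty}\le\frac{C}{T-t},
\]
and $|u(t,X)|\le C+C\,(T-t+\dist(X,\Gamma))^{-1}$.
\end{theorem}

The solution is classical if $m\ge4$. It is determined by its initial data, by the lowest order energy estimate of Section~\ref{sec:lin}. Hence global well-posedness fails in $H^m\times H^{m-1}$ for every $m\geq2$.

Section~\ref{sec:lin} contains the weighted energy estimates. In Section~\ref{sec:profile} we find a self-similar solution of \eqref{model} and solve the linearization around it. In Section~\ref{sec:formal} we use it to solve \eqref{HNS} to infinite order at the singular circle. Section~\ref{sec:data} deals with the pressure and produces a compactly supported approximate solution. The proof is completed in Section~\ref{sec:final}.

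\begin{remark}[On the regularity of the data]
The data depend on $m$. We do not prove blow-up for a single $C^\infty$ datum, and we make no claim about stability of the singularity.
\end{remark}

\subsection{Theoretical preliminaries and assumptions}
Let $H$ and $V$ be the usual solenoidal subspaces of $L^2$ and $H^1$, including the boundary conditions. Let $\PP$ be the Leray projection and $\mathsf A$ the Stokes operator. We use the following facts \cite{Temam}: $\mathsf A$ is self-adjoint and non-negative, $1+\mathsf A:V\to V'$ is an isomorphism, $\PP$ is bounded on $H^k$, and $(1+\mathsf A)^{-1}$ maps $H\cap H^k$ boundedly into $H^{k+2}$ for all $k\ge0$.

\subsubsection{Normalization}
Choose a closed disc of radius $3\ell$ embedded in $\Omega$ and take its center as the origin. We measure length, time, and velocity in the units $\ell$, $\ell\sqrt{\tau/\nu}$, and $\nu/\ell$, and we reverse time. Then \eqref{HNS} becomes
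\begin{equation}\label{rev}
u_{tt}-au_t+\mathsf Au+\PP\dv(u\otimes u)=0,\qquad a=\ell/\sqrt{\tau\nu}.
\end{equation}
We seek a solution for $0<t\le T$ that is singular at $t=0$ on the unit circle. We fix $c=3/5$ and $\beta=4/5$.

\subsubsection{Polar coordinates}
Write $X=e^x(\cos y,\sin y)$ and $h=e^x$. In Sections~\ref{sec:formal} and~\ref{sec:data}, a vector field is represented by $u=(u_1,u_2)$, its radial and azimuthal components multiplied by $h$. There $\dv$, $\curl$, $\Delta$, and $\nabla^\perp=(-\pa_y,\pa_x)$ are the flat operators in $(x,y)$. The physical divergence is $h^{-2}\dv u$, and the vorticity is $\omega=h^{-2}\curl u$. For divergence-free $u$, the left-hand side of \eqref{rev} equals, up to a gradient,
\[
\LL u=u_{tt}-au_t-\mathcal Du+h^{-2}\dv\mathcal T(u,u),
\]
where
\[
\mathcal Du=\nabla^\perp(h^{-2}\curl u),\qquad
\mathcal T(u,v)=\tfrac12\big(u\otimes v+v\otimes u-(u\cdot v)\,\mathrm{Id}\big).
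\]
Indeed, the last term of $\LL u$ is $\omega\,(-u_2,u_1)$. We denote the mean in $y$ by $\av{g}$, set $g^\sharp=g-\av g$, and measure residuals by
\[
\CC F=\big((\curl F)^\sharp,\av{F_2}\big).
\]
The field
\begin{equation}\label{rep}
[F]=\big(-\pa_y^{-1}(\curl F)^\sharp,\av{F_2}\big)
\end{equation}
satisfies $\CC[F]=\CC F$ and $\curl[F]=\curl F$. Inverse derivatives are always taken with mean zero.

\subsubsection{Notation}
The symbol $\pa^n$ stands for any derivative of order $n$. On a small half-disc in variables $(t,b)$, $t\ge0$, let $r=(t^2+b^2)^{1/2}$. The class $S^\gamma$ consists of the functions that are smooth for $b\ne0$ and satisfy
\[
|(r\pa_t)^i(b\pa_b)^jf|\le C_{ij}\,r^\gamma\qquad\text{for all }i,j.
\]
We use the same notation for functions defined only for $b>0$. We write $f\in S^\gamma_k$ if $\pa_b^jf\in S^{\gamma-j}$ for $j\le k$, the derivatives being taken in the sense of distributions across $b=0$. Series whose terms have orders tending to infinity are summed asymptotically by the usual cut-off argument; cf.\ Proposition 18.1.3 in Ref.~\cite{Hormander}.

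\section{Analysis of the linear damped wave equation}\label{sec:lin}
For $0<T\le1$, let $\mathcal X_M$ be the space of functions with $\pa_t^jv\in C((0,T];H^{m-j}(\Omega))$ for $j\le m$ and
\[
\|v\|_M=\sup_{0<t\le T}\ \sum_{j+k\le m}t^{3(j+k)-M}\|\pa_t^jv(t)\|_{H^k}<\infty .
\]

\begin{theorem}\label{thm:lin}
Let $M>3m+1$ and $G,f\in\mathcal X_{M-1}$. The solution of
\[
v_{tt}-av_t+\mathsf Av=\PP(\dv G+f),\qquad v(0)=v_t(0)=0,
\]
takes values in $V$ and satisfies
\[
\|v\|_M\le C_*\Big(\frac1{M-3m}+T^2\Big)\big(\|G\|_{M-1}+\|f\|_{M-1}\big),
\]
where $C_*$ is independent of $M$ and $T$.
\end{theorem}

\begin{proof}
We may assume $\|G\|_{M-1}+\|f\|_{M-1}=1$.

\step{Step 1: Time derivatives.}
The source $F=\PP(\dv G+f)$ lies in $C^m([0,T];V')$, and its derivatives up to order $m$ vanish at $t=0$. The equation generates a group on $H\times V'$, so $(v,v_t)\in C^m([0,T];H\times V')$. The energy estimate in this space, which corresponds to testing the $j$ times differentiated equation with $(1+\mathsf A)^{-1}\pa_t^{j+1}v$, gives
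\begin{equation}\label{en}
\|\pa_t^jv(t)\|_{L^2}+\|\pa_t^{j+1}v(t)\|_{V'}\le C\int_0^t\|\pa_t^jF\|_{V'}\le\frac{C\,t^{M-3j}}{M-3m},\qquad j\le m .
\end{equation}

\step{Step 2: Space derivatives.}
We use induction on $k$ in
\[
(1+\mathsf A)\pa_t^jv=\pa_t^jF-\pa_t^{j+2}v+a\pa_t^{j+1}v+\pa_t^jv,\qquad j+k\le m,
\]
estimating the right-hand side in $V'$ if $k=1$ and in $H^{k-2}$ if $k\ge2$. After multiplication by $t^{3(j+k)-M}$, the terms containing $v$ are covered by \eqref{en} or by the induction hypothesis. The source involves only $j+k-1$ derivatives of $G$ and $f$, so it contributes at most $Ct^2$.
\end{proof}

\section{Self-similar solutions of the reduced system}\label{sec:profile}
In the variables $t$ and $b=x+ct$, the wave operator in \eqref{model} is the product of
\[
\pa_+=\pa_t+(c-1)\pa_b,\qquad \pa_-=\pa_t+(c+1)\pa_b .
\]
We therefore consider the first order system
\begin{equation}\label{red}
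\pa_+P_0=\pa_-Q_0=R_0,\qquad \pa_tR_0+\beta W_0R_0=0,\qquad W_0=\tfrac12(P_0-Q_0).
\end{equation}
The order to which $R_0$ vanishes at $b=0$ will determine the smoothness of the data.

\begin{theorem}\label{thm:profile}
For every sufficiently large $N$, system \eqref{red} has a solution with $P_0,Q_0\in S^{-1}_{m+3}$ homogeneous of degree $-1$, such that
\[
R_0=0,\quad W_0=\frac{(1+c)N}{\beta((1+c)t-b)}\quad(b<0),\qquad\quad
R_0=r^{-2}\Big(\frac br\Big)^{N-2}e^{\Upsilon}\quad(b>0),
\]
where $\Upsilon\in S^0$ is homogeneous of degree zero.
\end{theorem}

\begin{proof}
Set $\Lambda=(1+c)N$, $z=b/t$, $\zeta=z-c$, and $D=1-\zeta^2$. For $b>0$ we seek $\beta R_0=t^{-2}\varrho(\zeta)$ and $\beta W_0=t^{-1}g(\zeta)$, where
\begin{equation}\label{ode}
(Dg)'=\Lambda-\varrho,\qquad z\varrho'=(g-2)\varrho .
\end{equation}

\step{Step 1: Solutions regular at $\zeta=1$.}
For $\lambda\in[0,\Lambda]$, the equations
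\[
g(\zeta)=\frac1{\zeta+1}\int_0^1\big(\varrho(1+s(\zeta-1))-\Lambda\big)\,ds,\qquad
\varrho(\zeta)=\lambda\exp\int_1^\zeta\frac{g-2}{z}
\]
define a contraction for holomorphic $g$ on a small disc about $1$. This gives a solution of \eqref{ode} that depends continuously on $\lambda$. For $\lambda=0$ it is $\varrho=0$, $g=-\Lambda/(1+\zeta)$.

For $\lambda>0$, let $F(\varrho)=\varrho-\Lambda-\Lambda\log(\varrho/\Lambda)\ge0$ and $Y=D(g^2/2-2g)+zF(\varrho)$. From \eqref{ode},
\[
Y'=\zeta g^2+F(\varrho).
\]
Thus $Y'\ge0$ on $[0,1]$. On $(-c,0]$ we have $g^2\le C(Y+3)$, and so $Y'\ge-C(Y+3)$. Consequently $Y+3\le C(Y(1)+3)$ with an absolute constant $C$. The solution therefore exists on $(-c,1]$, with $\varrho>0$ and with $g$ bounded. If $\lambda=\Lambda$, then $Y(1)=0$, and $|g|\le C_1$ on $(-c,0]$ with $C_1$ independent of $N$.

\step{Step 2: Shooting.}
Let $\tilde g=D(g-1)$ and $E=Dz\varrho+\tilde g^2/2$. Since $(z\varrho)'=(g-1)\varrho$,
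\[
E'=-2\zeta z\varrho+(\Lambda+2\zeta)\tilde g .
\]
Hence $|E'|\le C_\Lambda(1+E)$ on $(-c,0]$. The functions $E$ are thus Lipschitz there, uniformly in $\lambda\in[0,\Lambda]$, and $E(-c^+)$ is continuous in $\lambda\in[0,\Lambda]$.

Let $\lambda>0$. As $g$ is bounded, \eqref{ode} shows that $\varrho$ is integrable and that $g(-c^+)$ exists. Then $z\varrho$ has a limit as well, which is zero by integrability. The identity $(z\varrho)'=(g-1)\varrho$ now forces $g(-c^+)\ge1$. Therefore
\[
g(-c^+)=1+\frac{\sqrt{2E(-c^+)}}{1-c^2}.
\]
This expression tends to $2+\Lambda/(1-c)>N$ as $\lambda\to0$, and it is at most $C_1$ for $\lambda=\Lambda$. If $N>C_1$, there is thus $\lambda\in(0,\Lambda)$ with $g(-c^+)=N$. By \eqref{ode}, this means $\int_{-c}^1\varrho=2\Lambda$.

\step{Step 3: Continuation and regularity.}
For $\zeta>1$ we have $(\zeta^2-1)g=\int_1^\zeta(\varrho-\Lambda)$ and $(z^2\varrho)'=zg\varrho$. As $\lambda<\Lambda$, the inequalities $\varrho<\Lambda$ and $g<0$ persist. The solution is therefore global, and $z^2\varrho$ is bounded. Extend $\varrho$ by zero to $\zeta\le-c$ and put
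\[
\beta P_0=-\frac1{t(\zeta+1)}\int_{-1}^\zeta\varrho,\qquad
\beta Q_0=-\frac1{t(\zeta-1)}\int_1^\zeta\varrho .
\]
Because $\int_{-c}^1\varrho=2\Lambda$, we have $\beta(P_0-Q_0)/2=g/t$ for $b>0$. This gives \eqref{red} and the formula for $b<0$.

Near $z=0$ we have $g>2$, so $\varrho$ is bounded and $g-N=O(z)$. Since $z\pa_z\log(z^{2-N}\varrho)=g-N$, the function $\log(z^{2-N}\varrho)$ is bounded there. By induction in \eqref{ode}, so are all its $z\pa_z$-derivatives. Near $t=0$, $b>0$, the bounded functions $bP_0$, $bQ_0$, $b^2R_0$ solve a regular system of ordinary differential equations in $t/b$. They are therefore smooth up to $t=0$, and $b^2R_0$ stays positive. Thus $\Upsilon\in S^0$ and $P_0,Q_0\in S^{-1}$. Finally, $P_0$ and $Q_0$ are continuous across $b=0$. Solving \eqref{red} for their $b$-derivatives repeatedly gives $P_0,Q_0\in S^{-1}_{m+3}$ if $N>m+4$.
\end{proof}

We now fix such an $N$ with $N\ge4m+16$. Note that $R_0S^\gamma\subset S^{\gamma-2}_{m+2}$ after extension by zero. Next we solve the linearized system with only a small loss of order.

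\begin{lemma}\label{lem:red}
Let $\gamma\ge1$ and $F_\pm\in S^{\gamma-2}_{m+2}$. There are $P,Q\in S^{\gamma-5/4}_{m+3}$ and $\chi\in S^{\gamma-1/4}$, the latter defined for $b>0$, such that
\begin{equation}\label{linred}
\pa_+P-R_0\chi=F_+,\qquad \pa_-Q-R_0\chi=F_-,\qquad \pa_t\chi+\tfrac\beta2(P-Q)=0
\end{equation}
for small $r$, the last equation being imposed for $b>0$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Separation of variables.}
Write $(b,t)=r(\cos\alpha,\sin\alpha)$, $\rho(\alpha)=r^2R_0$, and
\[
\ell_0=\cos\alpha,\qquad \ell_\pm=\cos\alpha-(c\mp1)\sin\alpha .
\]
Each of these three functions has one zero in $[0,\pi]$, and the zeros are ordered as $0<\alpha_-<\pi/2<\alpha_+<\pi$. For unknowns $r^{s-1}p(\alpha)$, $r^{s-1}q(\alpha)$, $r^s\chi(\alpha)$ and sources $r^{s-2}f_\pm(\alpha)$, we obtain
\begin{equation}\label{mellin}
\begin{gathered}
\ell_+p'-(s-1)\ell_+'p=\rho\chi+f_+,\qquad \ell_-q'-(s-1)\ell_-'q=\rho\chi+f_-,\\
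\ell_0\chi'-s\ell_0'\chi=-\tfrac\beta2(p-q)+f_0,
\end{gathered}
\end{equation}
with $f_0=0$. For the moment we allow any $f_0$. Let $s$ range over a closed vertical strip of positive width inside $\gamma-\frac14<\operatorname{Re}s<\gamma$ that contains no integer. We use the seminorms $\sup|(\ell_0\pa_\alpha)^j\,\cdot\,|$. A solution operator is called \emph{tame} if it is holomorphic in $s$ and each seminorm of the solution is bounded by a polynomial in $|s|$ times finitely many seminorms of the source.

\step{Step 2: The interval $[0,\pi/2)$.}
We look for the solution that is smooth at $\alpha_-$ and has $p(\alpha_-)=\chi(\alpha_-)=0$. Its Taylor coefficients at $\alpha_-$ are determined recursively. The only $s$-dependent divisors are $j-(s-1)$, $j\geq0$, so each coefficient grows at most polynomially in $s$. After subtracting a Taylor polynomial, we may assume that the sources are bounded by $K|\alpha-\alpha_-|^n$, where $n>\gamma$ is an integer. We invert each equation $\ell\phi'-s'\ell'\phi=G$ in \eqref{mellin} by
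\[
\phi(\alpha)=\int_{\alpha_-}^\alpha\Big(\frac{\ell(\alpha)}{\ell(\alpha')}\Big)^{s'}\frac{G(\alpha')}{\ell(\alpha')}\,d\alpha' .
\]
The moduli of these kernels are independent of $\operatorname{Im}s$. Let $|\phi|_\alpha$ be the supremum of $|\phi(\alpha')|\,|\alpha'-\alpha_-|^{-n}$ over $\alpha'$ between $\alpha_-$ and $\alpha$. Using $n>\gamma$ and $\rho\le C\ell_0$, we obtain
\[
|p|_\alpha+|q|_\alpha\le C|\rho\chi|_\alpha+CK,\qquad
|\rho\chi|_\alpha\le C\Big|\int_{\alpha_-}^\alpha\big(|p|_{\alpha'}+|q|_{\alpha'}\big)\,d\alpha'\Big|+CK .
\]
These are Volterra inequalities. Successive approximation therefore gives a unique solution with $p$, $q$, $\rho\chi$ bounded by $CK|\alpha-\alpha_-|^n$. The function $\chi$ obeys the same bound because $\operatorname{Re}s>0$. By uniqueness, the full solution does not depend on $n$. Differentiating \eqref{mellin}, with $n$ taken large near $\alpha_-$, bounds all seminorms. The solution operator is thus tame.

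\step{Step 3: A homogeneous solution.}
On $[0,\pi/2)$, insert $(p,q,\chi)=\ell_+^{s-1}(\tilde p,\tilde q,\tilde\chi)$ into the homogeneous system. The Wronskians $w_i=\ell_i\ell_+'-\ell_i'\ell_+$, $i\in\{-,0\}$, are non-zero constants, and we find
\[
\ell_+\tilde p'=\rho\tilde\chi,\quad
(s-1)\frac{w_-}{\ell_+}\tilde q=\rho\tilde\chi-\ell_-\tilde q',\quad
(s-1)\frac{w_0}{\ell_+}\tilde\chi=\ell_0'\tilde\chi-\ell_0\tilde\chi'-\tfrac\beta2(\tilde p-\tilde q).
\]
There is a formal solution in powers of $(s-1)^{-1}$ with leading term $(1,0,0)$. At each order $\tilde q$ and $\tilde\chi$ are found algebraically and $\tilde p$ by integration, and all coefficients have finite seminorms. We truncate at a high order and remove the error by Step 2. This gives an exact homogeneous solution $(p^*,q^*,\chi^*)$, holomorphic in $s$ with polynomially bounded seminorms, such that
\[
p^*(\pi/2)=(1-c)^{s-1}\big(1+O(|s|^{-1})\big).
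\]
Hence there is a line $\operatorname{Re}s=\gamma'$ in the strip on which $|p^*(\pi/2)|$ is bounded away from zero.

\step{Step 4: Matching.}
On $(\pi/2,\pi]$ we have $\rho=0$. The equation for $p$ has a unique solution smooth at $\alpha_+$, and it is tame by the scalar version of Step 2. For $\operatorname{Re}s=\gamma'$, we add a multiple of $(p^*,q^*,\chi^*)$ to the solution from Step 2 so that $p$ is continuous at $\pi/2$. We then continue $q$ across $\pi/2$ by its equation, which is regular on $[\pi/2,\pi]$.

Multiply $F_\pm$ by a cut-off equal to one near $r=0$, and take $f_\pm=\int_0^\infty F_\pm r^{1-s}\,dr$ and $f_0=0$. All seminorms of $f_\pm$ decay rapidly along $\operatorname{Re}s=\gamma'$. Inverting the Mellin transform on this line and taking real parts gives a solution of \eqref{linred} with $\chi\in S^{\gamma'}$ and with $P,Q\in S^{\gamma'-1}$ continuous across $b=0$. Solving \eqref{linred} for $\pa_bP$ and $\pa_bQ$ repeatedly yields $P,Q\in S^{\gamma'-1}_{m+3}$.
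\end{proof}

\section{A formal solution near the singular circle}\label{sec:formal}
For small $t$ and $|x|$, we introduce the phase and the ray label
\[
\theta=t+\beta y+\Theta(x),\qquad b=ct+c\int_0^x\frac{h^2}{\Theta'},\qquad
\text{where }\ \Theta(x)=\int_0^x\sqrt{h^2-\beta^2}.
\]
Then $b_x=1+O(x)$, $\Theta'=c+O(x)$, and $r\simeq t+|x|$. In the region $t\le|x|$ we have $|b|\simeq r$. We write
\[
u=(0,W)+\nabla^\perp\psi,\qquad W=W(t,x),\quad\av\psi=0 .
\]

\begin{theorem}\label{thm:formal}
For small $r$ there is a field $u^{\rm f}=(0,W)+\nabla^\perp\psi$ with the following properties. All derivatives are taken in $(t,x,y)$, in the sense of distributions on $t>0$.
\begin{itemize}
\item[(a)] $|\pa^nW|\lesssim r^{-1-n}$ for $n\le m+3$, and $|\pa^n\psi|\lesssim r^{1-2n}$ for $n\le m+4$.
\item[(b)] $|\pa^n\CC\LL u^{\rm f}|\le C_Lr^L$ for $n\le m$ and every $L$.
\item[(c)] In the region $t\le|x|$, the field is smooth, and (a) and (b) hold for all $n$.
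\item[(d)] $W=W_0(t,b)+O(r^{-1/4})$, and $\psi=0$ for $b\le0$. For each $n\in\mathbb N$, the function $\psi$ has period $2\pi2^{-n}$ in $y$ where $b^2\le2^{-n}$.
\end{itemize}
\end{theorem}

\begin{proof}
We use the coordinates $(t,b,\theta)$. In this proof, $\pa_t$ is taken at fixed $(b,\theta)$ and $\mathrm D_t$ at fixed $(x,y)$, so that
\[
\mathrm D_t=\pa_t+c\pa_b+\pa_\theta,\qquad \pa_x=b_x\pa_b+\Theta'\pa_\theta,\qquad \pa_y=\beta\pa_\theta .
\]
Let $\mathsf D_n$ denote any differential operator in $(t,b)$ of order at most $n$ with smooth coefficients. By the choice of $\theta$ and $b$,
\begin{equation}\label{ops}
\Delta=h^2\pa_\theta^2+\mathsf D_1\pa_\theta+\mathsf D_2,\qquad
h^2(\mathrm D_t^2-a\mathrm D_t)-\Delta=2h^2\pa_t\pa_\theta+\mathsf D_0\pa_\theta+\mathsf D_2 .
\end{equation}

\step{Step 1: Oscillating symbols.}
Let $O^\gamma$ consist of the smooth functions $\varphi(t,b,\theta)$ on $b>0$ that have mean zero, have the periodicity stated in (d), and satisfy
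\[
|(r\pa_t)^i(b\pa_b)^j(b^2\pa_\theta)^k\varphi|\le C_{ijk}\,r^\gamma\qquad\text{for all }i,j,k .
\]
Since the period is at most $Cb^2$, the operator $\pa_\theta^{-1}$ maps $O^\gamma$ into $b^2O^\gamma$. A derivative in $(t,b)$ costs at most a factor $b^{-1}$, and $\pa_\theta$ costs $b^{-2}$. Also $O^\gamma O^{\gamma'}\subset S^{\gamma+\gamma'}+O^{\gamma+\gamma'}$. Choose $\kappa\in C_c^\infty(1,4)$ with $\sum_{n\in\mathbb Z}\kappa(2^ns)^2=1$ for $s>0$. Then
\[
\varphi_0=\sqrt2\sum_{n}\kappa(2^nb^2)\cos(2^n\theta/\beta)
\]
satisfies $\varphi_0\in O^0$, $\pa_t\varphi_0=0$, and $\av{\varphi_0^2}=1$. Put $A=(R_0/(c\beta))^{1/2}$, so that $2\pa_tA+\beta W_0A=0$. Our ansatz is
\[
\psi=A\,\pa_\theta^{-1}\varphi\quad(b>0),\qquad \psi=0\quad(b\le0).
\]

\step{Step 2: The equations.}
With $R=\av{\psi_x\psi_y}$ and an auxiliary state $Z(t,x)$, define
\[
E_W=h^2\mathrm D_tW-Z_x,\qquad E_Z=(\mathrm D_t-a)Z-W_x+2W-R .
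\]
With $\tilde\omega=h^{-2}\Delta\psi$, a direct computation gives
\begin{align}
h^2\av{(\LL u)_2}&=(\mathrm D_t-a)E_W+\pa_xE_Z,\label{mean}\\
(\curl\LL u)^\sharp&=\big(h^2(\mathrm D_t^2-a\mathrm D_t)-\Delta+\beta W\pa_\theta\big)\tilde\omega-\beta\psi_\theta(h^{-2}W_x)_x
+\beta b_x(\psi_b\tilde\omega_\theta-\psi_\theta\tilde\omega_b)^\sharp.\label{osc}
\end{align}
Our unknowns are $P=Z+W$, $Q=Z-W$, and $\varphi$. Our residuals are $E_\pm=E_Z\pm E_W$ and $E_0=h^{-2}A^{-1}\pa_\theta^{-2}(\curl\LL u)^\sharp$. We say that
\begin{itemize}
\item $(P,Q,\varphi)$ has order $\gamma$ if $P,Q\in S^{\gamma-1}_{m+3}$ and $\varphi\in O^\gamma$;
\item $(E_+,E_-,E_0)$ has order $\gamma$ if $E_\pm\in S^{\gamma-2}_{m+2}$ and $E_0\in O^{\gamma-1}$.
\end{itemize}
Define $\mathcal N=(\mathcal N_+,\mathcal N_-,\mathcal N_0)$ by
\begin{equation}\label{res}
\begin{gathered}
E_+=\pa_+P-R_0\av{\varphi^2}+\mathcal N_+,\qquad E_-=\pa_-Q-R_0\av{\varphi^2}+\mathcal N_-,\\
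E_0=2\pa_t\varphi+\beta(W-W_0)\varphi+\mathcal N_0 .
\end{gathered}
\end{equation}
We claim that $\mathcal N$ is a sum of linear and bilinear terms, each of which gains one order. That is, a linear term maps order $\gamma$ to order $\gamma+1$, and a bilinear term maps orders $\gamma,\gamma'$ to order $\gamma+\gamma'+1$.

The terms in $\mathcal N_\pm$ are smooth multiples of $P$ and $Q$, first derivatives of $P$ and $Q$ with smooth coefficients vanishing at $r=0$, and
\[
R_0\av{\varphi^2}-R=\beta(c-\Theta')A^2\av{\varphi^2}-\beta b_x\av{A\varphi\,\pa_b\pa_\theta^{-1}(A\varphi)}.
\]
Compared with $R_0\av{\varphi^2}$, these two terms gain a factor $r$ and a factor $b$, respectively.

For $\mathcal N_0$, note that \eqref{ops} gives $\tilde\omega=\pa_\theta(1+\mathsf D_1\pa_\theta^{-1}+\mathsf D_2\pa_\theta^{-2})(A\varphi)$. The linear terms of $\mathcal N_0$ thus contain at most two derivatives in $(t,b)$ for each factor $\pa_\theta^{-1}$, so they preserve $O^\gamma$. The terms containing $W$ are smooth multiples of
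\[
(h^{-2}-1)W\varphi,\qquad WA^{-1}(\mathsf D_1\pa_\theta^{-1}+\mathsf D_2\pa_\theta^{-2})(A\varphi),\qquad (h^{-2}W_x)_x\,\pa_\theta^{-2}\varphi,
\]
and each gains a factor $r$ or $b$ over $W\varphi$. The last term of \eqref{osc} contributes an expression quadratic in $\varphi$ with the net factor $Ab\in S^0$. This proves the claim.

\step{Step 3: Iteration.}
By \eqref{red}, the triple $(P_0,Q_0,\varphi_0)$ has a residual of order $1$. Suppose that $(P,Q,\varphi)$ differs from it by a triple of order $3/4$ and has a residual of order $\gamma\ge1$. Set
\[
\varphi_1=-\tfrac12\int_0^tE_0(t',b,\theta)\,dt'\in O^\gamma .
\]
Let $(\hat P,\hat Q,\chi)$ be given by Lemma~\ref{lem:red} for $F_\pm=-E_\pm+2R_0\av{\varphi_0\varphi_1}$. Put $\hat\varphi=\varphi_1+\frac12\chi\varphi_0$ and $\hat W=\frac12(\hat P-\hat Q)$. The correction $(\hat P,\hat Q,\hat\varphi)$ has order $\gamma-\frac14$, and for small $r$,
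\[
\pa_+\hat P-2R_0\av{\varphi_0\hat\varphi}=-E_+,\quad
\pa_-\hat Q-2R_0\av{\varphi_0\hat\varphi}=-E_-,\quad
2\pa_t\hat\varphi+\beta\hat W\varphi_0=-E_0 .
\]
Errors supported away from $r=0$ have every order. By \eqref{res}, the rest of the new residual consists of the change in $\mathcal N$, which has order $\gamma+\frac34$, and of products of the correction with terms of order $\frac34$. It therefore has order $\gamma+\frac12$. Iterating and summing the corrections asymptotically, we obtain a triple whose residual has every order and which differs from $(P_0,Q_0,\varphi_0)$ by a triple of order $3/4$.

\step{Step 4: Pointwise bounds.}
For $b>0$, each derivative in $(t,x,y)$ costs at most $b^{-2}$. Hence
\[
|\pa^n\psi|\lesssim Ab^{2-2n},\qquad |\pa^n(\curl\LL u)^\sharp|\lesssim Ab^{-4-2n}r^L,\qquad A\lesssim r^{-1}(b/r)^{N/2-1}.
\]
Since $N/2-1\ge2m+7$, these derivatives vanish at $b=0$ in the ranges of $n$ stated in (a) and (b), and they satisfy the asserted bounds. The bounds for $W$ and for the mean residual follow from $W\in S^{-1}_{m+3}$ and \eqref{mean}. Where $|b|\simeq r$, no restriction on $n$ is needed. Property (d) holds by construction.
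\end{proof}

\section{Correction of the Cauchy data}\label{sec:data}
Theorem~\ref{thm:lin} requires a residual that vanishes to high order on all of $\{t=0\}$, not only on the circle. Removing it by a Taylor expansion in $t$ involves solving Poisson equations. This creates potential flows that do not vanish on the circle and would destroy Theorem~\ref{thm:formal}(b). We cancel them by adding small, rapidly oscillating Cauchy data at $t=0$.

\begin{theorem}\label{thm:app}
There is $K>0$ with the following property. For every $M\in\mathbb N$ there are fields $U$ and $f$, defined for small $t>0$ and supported in $|x|\le1$, such that $\dv U=0$, $\curl(\LL U-f)=0$, the difference $U-u^{\rm f}$ is bounded near $r=0$, and
\[
|U|\le\frac Kt+C,\qquad |\pa^nU|\le C(t+|x|)^{-1-2n}\ \ (n\le m+3),\qquad |\pa^nf|\le Ct^M\ \ (n\le m).
\]
The constant $C$ may depend on $M$, but $K$ does not.
\end{theorem}

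\subsection{The Poisson equation with moment conditions}
Let $k$ be a large power of $2$ and $\delta=\frac12k^{-1/2}$. We work separately on the two intervals $I=(x_0,x_1)\in\{(-1,0),(0,1)\}$, with functions of period $2\pi/k$ in $y$. Set
\[
d(x)=\big(\delta^{-1}+(x-x_0)^{-1}+(x_1-x)^{-1}\big)^{-1}\simeq\min\{\delta,\dist(x,\pa I)\}.
\]
We write $g\in\Sigma^\gamma$ if $|\pa^ng|\le C_nd^{\gamma-2n}$ for all $n$, and we put $\Sigma^\infty=\bigcap_\gamma\Sigma^\gamma$. Let $\Xi^\gamma$ be the real Banach space of sequences $\mathbf q=(q^0_\eta,q^1_\eta)_{\eta\in k\mathbb Z\setminus\{0\}}$ with $q^i_{-\eta}=\overline{q^i_\eta}$ and finite norm $\sup|\eta|^\gamma|q^i_\eta|$. \emph{Until $\delta$ is fixed, membership in these classes is understood with bounds independent of $\delta$.}

For $g=\sum_{\eta\ne0}\hat g_\eta(x)e^{i\eta y}$, we define the moments
\[
(\mathcal Mg)^i_\eta=\int_Ie^{-|\eta||x-x_i|}\hat g_\eta(x)\,dx,\qquad i=0,1 .
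\]
We also set $\mathcal ER=h^{-1}\pa_x\pa_y(h^{-1}R)$. This is the vorticity source produced by an azimuthal stress $R$: with $e_2=(0,1)$,
\begin{equation}\label{stress}
\curl\big(h^{-2}\dv(R\,\mathcal T(e_2,e_2))\big)=\mathcal ER .
\end{equation}

\begin{lemma}\label{lem:poisson}
There are linear operators $B$ and $\mathcal G$ such that the following holds for every $\gamma\ge4$. The operator $B$ maps $\Xi^\gamma$ into $\Sigma^\gamma$, and $\mathcal M\mathcal EB=\mathrm{Id}$. If $\av g=0$ and $|g|\lesssim d^\gamma$, then $\mathcal Mg\in\Xi^\gamma$ and
\[
\Delta\mathcal Gg=g-\mathcal EB\mathcal Mg,\qquad \av{\mathcal Gg}=0,\qquad|\mathcal Gg|\lesssim d^{\gamma-4}.
\]
If moreover $g\in\Sigma^\gamma$, then $\mathcal Gg\in\Sigma^{\gamma-4}$.
\end{lemma}

\begin{proof}
The bound on $\mathcal Mg$ follows from $d\le|x-x_i|$. Write $n=|\eta|$, and fix a non-zero, non-negative $\phi\in C_c^\infty(1,2)$. We take $B\mathbf q$ to have the Fourier coefficients
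\[
h(x)\sum_{i=0,1}c^i_\eta\,\phi(n|x-x_i|).
\]
Integration by parts shows that the moments of $\mathcal EB\mathbf q$ are obtained from $\eta\,(c^0_\eta,c^1_\eta)$ by a matrix whose diagonal entries have modulus $\simeq1$ and whose other entries are $O(e^{-n})$. For large $k$, we can therefore solve $\mathcal M\mathcal EB\mathbf q=\mathbf q$ with $|c^i_\eta|\lesssim n^{-\gamma-1}$. At a given $x$ only frequencies $n\simeq1/d(x)$ contribute, so $B\mathbf q\in\Sigma^\gamma$.

The function $G=g-\mathcal EB\mathcal Mg$ is $O(d^{\gamma-4})$ and has zero moments. Define $\mathcal Gg$ by its Fourier coefficients
\begin{equation}\label{green}
-\frac1{2n}\int_Ie^{-n|x-x'|}\hat G_\eta(x')\,dx'
=\int_{x_i}^x\frac{\sinh n(x-x')}{n}\,\hat G_\eta(x')\,dx',\qquad i=0,1 .
\end{equation}
The equality holds because the moments vanish. If $n\dist(x,\pa I)\ge1$, then $nd(x)\gtrsim1$ and $d(x')\lesssim d(x)(1+n|x-x'|)$, and we use the first expression. Otherwise we use the second one with the nearer endpoint. In both cases the coefficient is $O(n^{-2}d^{\gamma-4})$, which is summable in $\eta$. Interior estimates for $\Delta$ on discs of radius $d^2$ give the bounds on derivatives.
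\end{proof}

For a vector field $F$ we now put
\[
\mathcal PF=\av{F_2}e_2+\nabla^\perp\mathcal G(\curl F)^\sharp,\qquad \mathcal KF=\mathcal M(\curl F)^\sharp .
\]
The field $\mathcal PF$ is divergence-free, and
\begin{equation}\label{K0}
\mathcal KF=0\quad\Longrightarrow\quad\CC(F-\mathcal PF)=0 .
\end{equation}
For $\gamma\ge6$, the operator $\mathcal P$ maps $\Sigma^\gamma$ into $\Sigma^{\gamma-8}$, and $\mathcal K$ maps $\Sigma^\gamma$ into $\Xi^{\gamma-2}$.

We also need these operators on oscillating fields. Let $\mu\ge4$, $\sigma=d^{-\mu}$, and $\Phi'(x)=h\sigma$. Let $\mathcal A^\gamma$ be the class of finite sums $\sum_{l\in\mathbb Z\setminus\{0\}}g_le^{il\Phi}$ with $g_l\in\Sigma^\gamma$. A derivative maps $\mathcal A^\gamma$ into $\mathcal A^{\gamma-\mu}$.

\begin{lemma}\label{lem:osc}
If $F\in\mathcal A^\gamma$ and $\gamma\ge\mu+4$, then $\mathcal PF\in\mathcal A^\gamma+\Sigma^\infty$, and $\mathcal KF\in\Xi^{\gamma'}$ for every $\gamma'$.
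\end{lemma}

\begin{proof}
For $g\in\Sigma^{\gamma'}$ we have $e^{-il\Phi}\Delta(ge^{il\Phi})=-l^2\Phi'^2(g+g_1)$ with $g_1\in\Sigma^{\gamma'+\mu-2}$. Iteration and asymptotic summation therefore give $\Psi\in\mathcal A^{\gamma+\mu}$ with $\av\Psi=0$ and $(\curl F)^\sharp-\Delta\Psi\in\Sigma^\infty$. Since $\Psi$ and $\nabla\Psi$ vanish on $\pa I$, integration by parts and \eqref{green} yield $\mathcal M\Delta\Psi=0$ and $\mathcal G\Delta\Psi=\Psi$. Lemma~\ref{lem:poisson} applies to the remainder.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:app}}
Let $J=M+m$. In exponents, $C$ denotes a number that depends only on $J$. We will choose first $\mu$, then a large exponent $L$, and finally $\delta$.

\step{Step 1: Cut-off and recursion.}
Let $\vartheta\in C_c^\infty(-1,1)$ satisfy $0\le\vartheta\le1$ and $\vartheta=1$ on $[-\frac12,\frac12]$. Put
\[
u^\delta=\vartheta(x/\delta)We_2+\nabla^\perp(\vartheta(x/\delta)\psi),\qquad
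U_j=\pa_t^ju^\delta|_{t=0},\qquad f_j=\pa_t^j[\LL u^\delta]\big|_{t=0},
\]
with the notation \eqref{rep}. By Theorem~\ref{thm:formal}, $U_j$ and $f_j$ have period $2\pi/k$ in $y$ and belong to $\Sigma^{-C}$ for $j\le J+1$. On $|x|\le\delta/2$, the field $f_j$ is independent of $\delta$ and vanishes to infinite order at $x=0$. On the rest of its support, $d\simeq\delta$. Hence
\begin{equation}\label{fj}
\delta^{\gamma}f_j\in\Sigma^{\gamma-C}\qquad\text{for all }\gamma\ge0 .
\end{equation}
We seek $U=u^\delta+w$ with $w=\sum_{j\le J+1}t^jw_j/j!$. Given divergence-free $w_0$ and $w_1$, define for $j<J$
\begin{equation}\label{rec}
w_{j+2}=aw_{j+1}+\mathcal Dw_j-\mathcal PF_j,\qquad
F_j=f_j+h^{-2}\dv\sum_{i\le j}\binom ji\mathcal T(2U_i+w_i,w_{j-i}).
\end{equation}
By \eqref{K0}, if $\mathcal KF_j=0$ for all $j<J$, then $\pa_t^j\CC\LL U=0$ at $t=0$, $x\in I$, for all $j<J$.

\step{Step 2: Zero Cauchy data.}
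Let $w_j^0$ and $F_j^0$ correspond to $w_0=w_1=0$. We claim that $\delta^\gamma w^0_j$ and $\delta^\gamma F^0_j$ belong to $\Sigma^{\gamma-C}$ for all large $\gamma$. Since $d\le\delta$, this bound implies $w_j^0\in\Sigma^{-C}$. One factor of each product in \eqref{rec} can thus be estimated in $\Sigma^{-C}$, and the claim follows by induction from \eqref{fj}. As $\delta^{-1}\le2|\eta|^{1/2}$ for all frequencies $\eta$ that occur, we conclude that
\begin{equation}\label{base}
\tilde U_j:=U_j+w^0_j\in\Sigma^{-C},\qquad \mathcal KF^0_j\in\Xi^\gamma\quad\text{for every }\gamma .
\end{equation}

\step{Step 3: Oscillating Cauchy data.}
Let $\mathbf q=(\mathbf q_0,\dots,\mathbf q_{J-1})$ lie in the closed unit ball of
\[
\mathcal Y=\prod_{j<J}\Xi^{\,2L-j\mu+3\mu/4}.
\]
All bounds below are uniform in $\mathbf q$. Choose functions $\xi_l,\tilde\xi_l$ of $(x,y)$, $1\le l\le J$, such that
\begin{equation}\label{vdm}
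\frac12\,\pa_s^j\sum_{l=1}^J\big(\xi_l(1+\cos2ls)+\tilde\xi_l\sin2ls\big)\Big|_{s=0}=d^{\,j\mu-2L}B\mathbf q_j,\qquad j<J .
\end{equation}
The even and the odd $j$ give two Vandermonde systems in the numbers $l^2$, both of full row rank. We use a fixed right inverse. Then $\xi_l,\tilde\xi_l\in\Sigma^{3\mu/4}$ depend linearly on $\mathbf q$. Set
\[
V_l(s)=(1+\xi_l)\cos ls+\tilde\xi_l\sin ls,\qquad
v_j^*=d^L\sigma^j\sum_{l=1}^JV_l^{(j)}(0)\cos(l\Phi)\,e_2\in\mathcal A^{L-j\mu}.
\]
The $v_j^*$ are the time derivatives at $t=0$ of a sum of standing waves. We start \eqref{rec} from
\[
w_j=\nabla^\perp\Big(d^L\sigma^j\sum_{l=1}^JV_l^{(j)}(0)\frac{\sin(l\Phi)}{l\Phi'}\Big),\qquad j=0,1 .
\]
The differences $v_j=w_j-w_j^0$ satisfy
\begin{equation}\label{recv}
v_{j+2}=av_{j+1}+\mathcal Dv_j-\mathcal P(h^{-2}\dv T_j),\qquad
T_j=\sum_{i\le j}\binom ji\mathcal T(2\tilde U_i+v_i,v_{j-i}).
\end{equation}
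We claim that, for $L$ large in terms of $\mu$ and $J$,
\begin{equation}\label{claim}
v_j-v_j^*\in\mathcal A^{L-(j-1)\mu-C}+\Sigma^{2L-(j-1)\mu-C},\qquad j\le J+1 .
\end{equation}
This is immediate for $j=0,1$. Assume it up to the index $j+1$. A product of $\tilde U_i$ with an oscillating term is again oscillating, so
\[
T_j\in\mathcal A^{L-j\mu-C}+\Sigma^{2L-j\mu-C}.
\]
By Lemmas~\ref{lem:poisson} and~\ref{lem:osc}, $\mathcal P(h^{-2}\dv T_j)$ lies in the class that \eqref{claim} prescribes for the index $j+2$. So do $av_{j+1}$ and $\mathcal D(v_j-v_j^*)$. Finally, $V_l''=-l^2V_l$ and $\Phi'=h\sigma$ give $\mathcal Dv^*_j-v^*_{j+2}\in\mathcal A^{L-(j+1)\mu-C}$. This proves \eqref{claim}.

\step{Step 4: Cancellation of the moments.}
By \eqref{claim} and the Leibniz rule,
\[
T_j\in\tfrac12d^{2L}\sigma^j\sum_l(V_l^2)^{(j)}(0)\,\mathcal T(e_2,e_2)+\mathcal A^{L-j\mu-C}+\Sigma^{2L-(j-1)\mu-C}.
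\]
Now $V_l^2=\cos^2ls+\xi_l(1+\cos2ls)+\tilde\xi_l\sin2ls$, up to terms quadratic in $(\xi_l,\tilde\xi_l)$, which lie in $\Sigma^{3\mu/2}$. The term $\cos^2ls$ produces a stress independent of $y$, which does not contribute to $\mathcal K$. By \eqref{vdm}, the linear terms produce the stress $B\mathbf q_j\,\mathcal T(e_2,e_2)$. Using \eqref{stress}, \eqref{base}, and Lemmas~\ref{lem:poisson} and~\ref{lem:osc}, we obtain
\[
\mathcal KF_j=\mathbf q_j+\mathbf e_j(\mathbf q),\qquad \mathbf e_j(\mathbf q)\in\Xi^{\,2L-j\mu+\mu-C}.
\]
We fix $\mu\ge4(C+1)$ with this $C$. Since $|\eta|\ge k$, it follows that $\|\mathbf e(\mathbf q)\|_{\mathcal Y}\lesssim1/k$ on the unit ball. By \eqref{rec}, the map $\mathbf e$ is a polynomial whose degree is bounded in terms of $J$. Polarization of its homogeneous parts shows that its Lipschitz constant on the unit ball is also $O(1/k)$. For large $k$, Banach's fixed-point theorem gives a solution of $\mathbf q=-\mathbf e(\mathbf q)$. Thus $\mathcal KF_j=0$ for all $j<J$.

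\step{Step 5: The residual.}
Let $n_*=J+m+3$. By \eqref{claim} and Step 2, we can choose $L$ so large that, once $\delta$ is fixed as in Step 4,
\[
|\pa^nw_j|\le C_\delta\,d^{\,M+2n_*+1}\qquad(n\le n_*,\ j\le J+1).
\]
The corrections on the two intervals, extended by zero, thus form a divergence-free $C^{n_*}$ field $w$. Put $U=u^\delta+w$ and $f=[\LL U]$. The bounds on $U$ follow from Theorem~\ref{thm:formal}(a). Since $U-\vartheta(x/\delta)u^{\rm f}$ is bounded, we may take $K=\sup t|u^{\rm f}|$, which does not depend on $M$.

The field $f$ is the sum of $[\LL u^\delta]$ and of terms containing a factor $w$. In the region $|x|\le t$, Theorem~\ref{thm:formal} and the vanishing of $w$ give $|\pa^nf|\lesssim t^M$ for $n\le m$. In the region $t\le|x|$, they show that the derivatives of $f$ up to order $J+m$ are bounded. There $\pa_t^jf|_{t=0}=0$ for $j<J=M+m$, so Taylor's formula in $t$ gives the same estimate. \qed

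\section{Blow-up for the nonlinear equation}\label{sec:final}
\begin{proof}[Proof of Theorem~\ref{main}]
We return to Cartesian components, which only changes the constants in Theorem~\ref{thm:app}. The field $\LL U-f$ is curl-free on $\R^2$ and supported in $|X|\le e$. It is therefore the gradient of a function supported in that disc. Hence, in $\Omega$,
\[
U_{tt}-aU_t+\mathsf AU+\PP\dv(U\otimes U)=\PP f .
\]
Thus $u=U+v$ solves \eqref{rev} if
\begin{equation}\label{fix}
v_{tt}-av_t+\mathsf Av=-\PP\big(\dv(U\otimes v+v\otimes U+v\otimes v)+f\big).
\end{equation}

\step{Step 1: The fixed point.}
A derivative falling on $U$ costs $t^{-2}$, whereas it carries the weight $t^3$ in the norm of $\mathcal X_M$. The Leibniz rule therefore gives
\[
\|U\otimes v+v\otimes U\|_{M-1}\le(C_mK+CT)\|v\|_M,
\]
where $C_m$ is independent of $M$. Since $m\ge2$, the Sobolev product estimates in two dimensions yield
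\[
\|v\otimes v'\|_{M-1}\le CT^{M+1-6m}\|v\|_M\|v'\|_M .
\]
Moreover, $\|f\|_{M-1}\le CT$. As $C_*$, $C_m$, and $K$ are all independent of $M$, we can choose $M\ge6m$ with
\[
\frac{C_*C_mK}{M-3m}\le\frac14 .
\]
We take $U$ and $f$ for this $M$, and then choose $T$ small. By Theorem~\ref{thm:lin}, equation \eqref{fix} defines a contraction of the closed unit ball of $\mathcal X_M$ into itself. Its fixed point gives a solution $u=U+v$ of \eqref{rev} on $(0,T]$ with the required regularity, and $\|v(t)\|_{H^2}\to0$ as $t\to0$.

\step{Step 2: The blow-up rate.}
The upper bounds follow from $|U|\le C(t+|x|)^{-1}$. On the annulus $-2t\le x\le-t$ we have $b<0$ for small $t$. By Theorems~\ref{thm:profile} and~\ref{thm:formal}(d), $u$ equals $W_0e_2+O(t^{-1/4})$ there, with $W_0\simeq1/t$. The area of the annulus is comparable to $t$, which gives both lower bounds. Undoing the normalization and the time reversal completes the proof.
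\end{proof}

\begin{remark}[On a priori estimates]
In the plane or on the torus, mollify the initial data from Theorem~\ref{main}. The resulting $C^\infty$ data are bounded in $H^m\times H^{m-1}$. By continuous dependence, their solutions converge to $u$ on every compact subinterval of $[0,T)$. Hence, even for $C^\infty$ solutions, the kinetic energy on a bounded time interval admits no bound in terms of the size of the data in any fixed Sobolev space.
\end{remark}

\subsection{Comparison to the results in the literature}
Theorem~\ref{main} covers the domains of Ref.~\cite{BNP} (torus), Refs.~\cite{PR,Hachicha} (plane), and Ref.~\cite{IRZ} (bounded domains). In each of these settings, it shows that no $\tau>0$ gives global existence for all data, in contrast to $\tau=0$. Unlike the results of Refs.~\cite{Escudero,Baerlin,Zhao}, it concerns the incompressible system itself, with its nonlocal pressure. The constructions in Refs.~\cite{LR,ABC} concern the unrelaxed Navier--Stokes and Euler equations in three dimensions, whose planar versions are globally regular. Our theorem does not address the quasilinear model of Ref.~\cite{RS}, in which only the viscous stress is relaxed and the energy is non-increasing.

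\begin{thebibliography}{99}
\bibitem{ABC} L. Alp\"oge, T. Buckmaster, and M. P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.
\bibitem{Baerlin} J. B\"arlin, Blow-up of solutions to relaxed compressible Navier--Stokes equations in divergence form, arXiv:2202.05634.
\bibitem{BW} J. Bourgain and W. Wang, Construction of blowup solutions for the nonlinear Schr\"odinger equation with critical nonlinearity, \emph{Ann. Scuola Norm. Sup. Pisa} 25 (1997) 197--215.
\bibitem{BNP} Y. Brenier, R. Natalini, and M. Puel, On a relaxation approximation of the incompressible Navier--Stokes equations, \emph{Proc. Amer. Math. Soc.} 132 (2004) 1021--1028.
\bibitem{Corvino} J. Corvino, Scalar curvature deformation and a gluing construction for the Einstein constraint equations, \emph{Comm. Math. Phys.} 214 (2000) 137--189.
\bibitem{CC} A. D. D. Craik and W. O. Criminale, Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations, \emph{Proc. Roy. Soc. London A} 406 (1986) 13--26.
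\bibitem{DLS} C. De Lellis and L. Sz\'ekelyhidi, Dissipative continuous Euler flows, \emph{Invent. Math.} 193 (2013) 377--407.
\bibitem{Escudero} C. Escudero, Blow-up of the hyperbolic Burgers equation, arXiv:0704.3710.
\bibitem{Hachicha} I. Hachicha, Global existence for a damped wave equation and convergence towards a solution of the Navier--Stokes problem, arXiv:1205.5166.
\bibitem{Hormander} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III} (Springer, 1985).
\bibitem{IRZ} A. Ilyin, Yu. Rykov, and S. Zelik, Hyperbolic relaxation of the 2D Navier--Stokes equations in a bounded domain, arXiv:1707.00121.
\bibitem{KLM} B. Kaltenbacher, I. Lasiecka, and R. Marchand, Wellposedness and exponential decay rates for the Moore--Gibson--Thompson equation arising in high intensity ultrasound, \emph{Control Cybernet.} 40 (2011) 971--988.
\bibitem{KN} B. Kaltenbacher and V. Nikoli\'c, The Jordan--Moore--Gibson--Thompson equation: well-posedness with quadratic gradient nonlinearity and singular limit for vanishing relaxation time, \emph{Math. Models Methods Appl. Sci.} 29 (2019) 2523--2556.
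\bibitem{LR} Z. Lei and X. Ren, Finite-time blowup for Navier--Stokes with smooth forcing, Parts I and II, arXiv:2609.35406 and arXiv:2611.06869.
\bibitem{Merle} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, \emph{Comm. Math. Phys.} 129 (1990) 223--240.
\bibitem{PR} M. Paicu and G. Raugel, Une perturbation hyperbolique des \'equations de Navier--Stokes, \emph{ESAIM Proc.} 21 (2007) 65--87.
\bibitem{RS} R. Racke and J. Saal, Hyperbolic Navier--Stokes equations I and II, \emph{Evol. Equ. Control Theory} 1 (2012) 195--215 and 217--234.
\bibitem{Rauch} J. Rauch, \emph{Hyperbolic Partial Differential Equations and Geometric Optics} (Amer. Math. Soc., 2012).
\bibitem{Schoewe} A. Sch\"owe, Blow-up results to certain hyperbolic model problems in fluid mechanics, \emph{Nonlinear Anal.} 144 (2016).
\bibitem{Temam} R. Temam, \emph{Navier--Stokes Equations: Theory and Numerical Analysis} (North-Holland, 1977).
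\bibitem{Zhao} Q. Zhao, Gradient catastrophe for solutions to the hyperbolic Navier--Stokes equations, arXiv:2604.13837.
\end{thebibliography}
\end{document}
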